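\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Sy}{{\mathcal S}}
\newcommand{\DD}{{\mathcal D}}
\renewcommand{\o}{\omega}
\title{Symplectic corks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the cork theorem \cite{cfhs,matveyev}, homeomorphic closed simply connected
four-manifolds become diffeomorphic once a contractible piece is removed from
each. We prove the symplectic version: if the symplectic classes and the first
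Chern classes correspond, the pieces can be chosen so that their complements
are symplectomorphic. For two cohomologous forms on the same manifold the piece
can be taken to be a smooth ball. The same holds for families of forms, subject
only to a necessary condition from obstruction theory. It follows that the
square of the Dehn twist on $T^*S^2$, which has infinite order up to symplectic
isotopy \cite{seidel98}, is symplectically isotopic to a map supported in a
ball. The proof crumples the two-skeleton, using an immersed punctured torus,
until all the forms in question induce the same folded area form on it.
\end{abstract}
\maketitle

Let $(X_0,\o_0)$ and $(X_1,\o_1)$ be closed simply connected symplectic
four-manifolds.

\begin{theorem} \label{th:cork}
Suppose that an isometry $H^2(X_0;\Z) \to H^2(X_1;\Z)$ takes $c_1(\o_0)$ to
$c_1(\o_1)$ and $[\o_0]$ to $[\o_1]$. Then there are compact contractible
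submanifolds $C_i \subset X_i$ of codimension zero, and a symplectomorphism
\[
(X_0 \setminus \Int C_0,\,\o_0) \longrightarrow (X_1 \setminus \Int C_1,\,\o_1)
\]
which induces the given isometry.
\end{theorem}

The assumption is clearly necessary. The smooth statement is due to Curtis,
Freedman, Hsiang and Stong \cite{cfhs} and to Matveyev \cite{matveyev}, and our
$C_i$ are diffeomorphic to their corks.

When the smooth manifold is fixed one can say more. Let $(X,\o)$ be a compact
simply connected symplectic four-manifold, possibly with boundary. Write
$\DD(X)$ for the group of diffeomorphisms which are the identity near
$\partial X$, and $\Sy(X)$ for the subgroup preserving $\o$. Let $\Omega(X)$ be
the space of symplectic forms $\o'$ such that $\o'-\o$ vanishes near
$\partial X$ and represents zero in $H^2(X,\partial X;\R)$, with base point
$\o$. A \emph{ball} is a smoothly embedded closed four-ball $B \subset \Int X$;
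no condition is placed on $\o|B$. We regard $\Omega(B)$ and $\Sy(B)$ as
subspaces of $\Omega(X)$ and $\Sy(X)$. A map $P \to \Omega(X)$ is called
\emph{formally trivial} if, on the complement of one interior point, it can be
deformed to the constant map $\o$ through nondegenerate two-forms which equal
$\o$ near $\partial X$.

\begin{theorem} \label{th:ball}
Let $P$ be a finite pointed complex. A based map $P \to \Omega(X)$ is based
homotopic to a map into $\Omega(B)$, for some ball $B$, if and only if it is
formally trivial.
\end{theorem}

It is not known whether cohomologous symplectic forms on a closed simply
connected four-manifold are always isotopic, or even diffeomorphic; see the
survey \cite{salamon}. Theorem \ref{th:ball} confines any difference between
them to a ball:

\begin{corollary} \label{th:two-forms}
Let $\o,\o'$ be cohomologous symplectic forms on a closed simply connected
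four-manifold. There is a diffeomorphism $f$, isotopic to the identity, such
that $f^*\o' = \o$ outside a ball.
\end{corollary}

Let $T \subset T^*S^2$ be the unit disc bundle and $\tau$ the Dehn twist. Seidel
\cite{seidel98} showed that the kernel of $\pi_0(\Sy(T)) \to \pi_0(\DD(T))$ is
infinite cyclic and generated by $\tau^2$. Later \cite{seidel03} he called an
automorphism $\phi$ of a closed symplectic manifold \emph{potentially fragile}
if $(\phi,\o)$ extends to a family $(\phi^s,\o^s)$, $0 \leq s < \epsilon$, in
which $\phi^s$ preserves $\o^s$ and is $\o^s$-symplectically isotopic to the
identity for $s>0$.

\begin{corollary} \label{th:twist}
Let $(\phi_r)$ be a path in $\DD(X)$ from the identity to $\phi \in \Sy(X)$,
such that the loop $(\phi_r^*\o)$ is formally trivial. Then $\phi$ is isotopic
in $\Sy(X)$ to a map supported in a ball. This applies to $\tau^2 \in \Sy(T)$
and, for closed $X$, to all potentially fragile automorphisms.
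\end{corollary}

Since a rescaled copy of $T$ surrounds any Lagrangian sphere, every squared Dehn
twist in every symplectic four-manifold can be supported in a ball. For a
localization theorem in the smooth category see \cite{kmpw}. Gromov
\cite{gromov85} proved that $\Sy(B)$ is contractible for star-shaped
$B \subset \R^4$. The restriction on the shape cannot be dropped:

\begin{corollary} \label{th:r4}
There is a ball $B$ in the standard symplectic $\R^4$ for which $\Sy(B)$ is
disconnected.
\end{corollary}

All these results come from making symplectic forms agree near a
two-dimensional complex. Gromov's $h$-principle for open manifolds connects the
forms by a path, but Moser's argument does not turn that path into an isotopy,
because the flow need not exist. Moser's argument does work near a submanifold
on which the forms already agree. We will therefore look for an embedding of
the complex on which all the forms induce the same two-form. The precise
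statement is as follows.

\begin{proposition} \label{th:skeleton}
Let $U$ be a four-manifold without boundary, and $A \subset K$ finite
subcomplexes of a smooth triangulation, such that the simplices of $K$ not in
$A$ have dimension $\leq 2$. Let $\o$ be a symplectic form on $U$, and $(\o_p)$
a smooth family of symplectic forms parametrized by a compact manifold $P$,
possibly with boundary. Assume that
\begin{enumerate}
\item $\o_p = \o$ near $A$, and $\o_p-\o$ represents zero in $H^2(K,A;\R)$;
\item near $K$, the family is homotopic to the constant family $\o$ through
nondegenerate two-forms which equal $\o$ near $A$.
\end{enumerate}
Then there is a smooth family $f_{p,s} \in \Diff_c(U \setminus A)$,
$0 \leq s \leq 1$, with $f_{p,0} = \id$, such that $f_{p,1}^*\o_p$ is
independent of $p$ near $K$.
\end{proposition}

The proof uses families parametrized by $q = (p,t) \in P \times [0,1]$. Such a
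family is \emph{based} if it is independent of $q$ for $t$ near $0$. A dot
denotes $\partial/\partial t$. A \emph{move} in an open set $N$ is a based
family $f_q \in \Diff_c(N)$ whose value at $t = 0$ is isotopic to the identity
in $\Diff_c(N)$. To apply a move to a based family of forms $\o_q$ means to
replace it by $f_q^*\o_q$. Suppose that a based family of embeddings of a
properly embedded submanifold of $N$ is equal to the inclusion outside a compact
set, and that its initial value is isotopic to the inclusion with compact
support. Then, by isotopy extension, it is the restriction of a move.

In the next two Lemmas $\Delta$ is a properly embedded submanifold of a
four-manifold $N$ without boundary. Moreover, $\o_q$ is a based family of
symplectic forms on $N$ which is independent of $q$ near $\Delta \setminus C$,
for some compact $C \subset \Delta$.

\begin{lemma} \label{th:moser}
Suppose that the pullback of $\o_q$ to $\Delta$ is independent of $q$. Then
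there is a move in $N$ after which $\o_q$ is independent of $q$ near $\Delta$.
It fixes $\Delta$ pointwise and is the identity for $t$ near $0$.
\end{lemma}

\begin{proof}
Take a tubular neighbourhood of $\Delta$ so thin that $\dot\o_q$ vanishes on it
over the complement of a compact set $C' \subset \Delta$. The radial homotopy
operator gives one-forms $\alpha_q$ with $d\alpha_q = \dot\o_q$, which vanish at
all points of $\Delta$ and over $\Delta \setminus C'$. Define $Y_q$ by
$\o_q(Y_q,\cdot) = -\alpha_q$, and multiply it by a compactly supported function
equal to $1$ near $C'$. The flow $f_q$ in the variable $t$ fixes $\Delta$. By
compactness there is a neighbourhood of $\Delta$ whose trajectories are not
affected by the cutoff, and there $f_q^*\o_q$ is independent of $t$, hence of
$q$.
\end{proof}

\begin{lemma} \label{th:crumple}
Suppose that $\Delta$ is an open two-disc and that $\int_\Delta \dot\o_q = 0$
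for all $q$. Then there is a move in $N$ after which the pullback of $\o_q$ to
$\Delta$ is independent of $q$.
\end{lemma}

This Lemma is the main step, and its proof is given last. The pullback which it
produces changes sign. That is why the argument does not conflict with the
rigidity of symplectic and Lagrangian surfaces.

\begin{proof}[Proof of Proposition \ref{th:skeleton}]
Near $K$ write $\o_p = \o + d\beta_p$, where $\beta_p$ is smooth in $p$ and
vanishes near $A$. Let $\eta_q$ be the homotopy from (2), equal to $\o$ for $t$
near $0$ and to $\o_p$ for $t$ near $1$. Choose formal one-jets of one-forms
whose formal exterior derivative is $\eta_q - \o$. We take them to be zero near
$A$ and for $t$ near $0$, and to be the jets of $\beta_p$ for $t$ near $1$.

We now use Gromov's $h$-principle, in the form of the holonomic approximation
theorem \cite[\S 3.1 and \S 10.2]{em}. It says that a compact family of formal
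jets, given near a polyhedron of positive codimension, can be
$C^0$-approximated by holonomic ones defined near a slightly isotoped
polyhedron. Nothing is changed where the family is holonomic already. This
gives diffeomorphisms $k_q$ and one-forms $\beta_q$ such that
$\o_q = k_q^*(\o + d\beta_q)$ is a based family of symplectic forms near $K$,
satisfying (1), with $\o_{(p,0)} = \o$ and $\o_{(p,1)} = \o_p$. Shrink $U$ so
that these forms are defined on all of it.

It is enough to find a sequence of moves in $U \setminus A$ after which $\o_q$
is independent of $q$ near $K$. Indeed, if $f_q$ is their composite, we obtain
$f_{p,s}$ by following an isotopy from $\id$ to $f_{(p,0)}$ and then the path
$t \mapsto f_{(p,t)}$. For each $d$-simplex of $K$ not in $A$, choose an open
set which meets $A \cup K^d$ exactly in the interior of that simplex. The moves
for the simplex will take place in this set.

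Apply Lemma \ref{th:moser} to each vertex not in $A$, and to the midpoint of
each edge not in $A$. Consider the simplicial two-cochain
\[
z_q(\sigma) = \int_\sigma (\o_q - \o_{(p,0)}).
\]
Moves do not change its class in $H^2(K,A;\R)$, which is zero. Hence
$z_q = \delta c_q$ for a relative one-cochain $c_q$, which we can take to depend
linearly on $z_q$. Near the midpoint of an edge $e$ not in $A$ choose
coordinates in which $\o_q = d\lambda$, $\lambda = x_1dx_2 + x_3dx_4$, and $e$
is the $x_1$-axis. Fix a small bump function $b(x_1)$. On the curve
\[
x_1 \longmapsto (x_1,\, 0,\, v\, b(x_1)\cos nx_1,\, b(x_1)\sin nx_1),
\qquad |v| \leq 1,
\]
the integral of $\lambda$ is $v\kappa_n$, where $\kappa_n \to \infty$ as
$n \to \infty$. For large $n$ we may therefore put $v = -c_q(e)/\kappa_n$, and
realize the resulting family of curves by a move inside the coordinate chart. Do
this for every such edge. By Stokes' theorem $z_q$ is replaced by
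$z_q - \delta c_q = 0$.

Next apply Lemma \ref{th:moser} to the interiors of the edges, where its
hypothesis is automatic. Now $\o_q$ is independent of $q$ near $A \cup K^1$.
The isotopies just used fix $K^1$ pointwise, so we still have $z_q = 0$. Thus
Lemma \ref{th:crumple} applies to the interior of each two-simplex not in $A$,
and after that so does Lemma \ref{th:moser}.
\end{proof}

\begin{lemma} \label{th:engulf}
Let $Z$ be a compact simply connected triangulated four-manifold, with
two-skeleton $Z^2$. Every neighbourhood of $Z^2 \cup \partial Z$ contains
$Z \setminus \Int B$ for some ball $B$. If $\partial Z$ is connected and
nonempty, every neighbourhood of $Z^2$ contains the complement of some open
collar of $\partial Z$.
\end{lemma}

\begin{proof}
The complement of a thin neighbourhood of $Z^2 \cup \partial Z$ is a regular
neighbourhood of a graph in $\Int Z$. The graph is null-homotopic. For graphs in
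a four-manifold homotopy implies isotopy, so an ambient isotopy carries the
graph, and then its regular neighbourhood, into the interior of a ball.

For the second statement, the complement of a neighbourhood of $Z^2$ lies in a
regular neighbourhood of $\partial Z \cup \Gamma$, where $\Gamma$ is a graph
with its free ends on $\partial Z$. The pair $(Z,\partial Z)$ is
$1$-connected, so $\Gamma$ can be homotoped into a collar with its ends fixed.
The same argument now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cork}]
The isometry is induced by a smooth $h$-cobordism \cite{kreck}. By the smooth
cork theorem, in the version of \cite{kirby96}, this is a product outside a
compact contractible sub-$h$-cobordism whose complement is simply connected. We
obtain a compact simply connected $Z$ with connected boundary, embedded in both
$X_0$ and $X_1$ with contractible complement, such that the isometry is
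$H^2(X_0) \cong H^2(Z) \cong H^2(X_1)$. Extend the identification to an open
neighbourhood $U$ of $Z$.

On $Z$ the forms $\o_0$ and $\o_1$ are cohomologous and define the same
orientation. They are sections of a bundle with fibre
$GL_4^+(\R)/Sp_4(\R) \simeq S^2$, and their primary difference class
$d \in H^2(Z;\Z)$ satisfies $2d = \pm(c_1(\o_0) - c_1(\o_1)) = 0$. The group is
torsion free, so $d = 0$ and the forms are homotopic over $Z^2$.

Apply Proposition \ref{th:skeleton} with $K = Z^2$, $A = \emptyset$ and
$P = \{0,1\}$. It gives $f_0,f_1 \in \Diff_c(U)$ with $f_0^*\o_0 = f_1^*\o_1$
near $Z^2$. By Lemma \ref{th:engulf} this equality holds on a submanifold $Z'$
obtained from $Z$ by removing a collar. Put
$C_i = X_i \setminus \Int f_i(Z')$. This is diffeomorphic to
$X_i \setminus \Int Z$, and $f_1f_0^{-1}$ is the required symplectomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ball}]
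The complement of a point of $\Int B$ deformation retracts to
$X \setminus \Int B$, so maps into $\Omega(B)$ are formally trivial.

Conversely, let $(\o_p)$ be formally trivial, with $\o_{p_0} = \o$. We may
replace $P$ by a homotopy equivalent compact manifold and assume that the family
is smooth. Attach an open collar to $X$, and apply Proposition
\ref{th:skeleton} with $A = \partial X$ and $K = X^2 \cup \partial X$. By Lemma
\ref{th:engulf}, $f_{p,1}^*\o_p$ is independent of $p$ near
$X \setminus \Int B$ for some ball $B$. Then
$(f_{p,s}f_{p_0,s}^{-1})^*\o_p$ is a based homotopy from the given map to a map
into $\Omega(f_{p_0,1}(B))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:two-forms}]
As a consequence of Taubes' work, cohomologous symplectic forms on a closed
four-manifold have the same first Chern class \cite[Corollary A]{salamon}. The
punctured manifold is homotopy equivalent to a wedge of two-spheres. Hence, as
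in the proof of Theorem \ref{th:cork}, the two forms are homotopic on it.
Theorem \ref{th:ball}, with $P$ consisting of two points, connects $\o'$ to some
$\Omega(B)$ by a path of cohomologous symplectic forms. Moser's theorem turns
this path into an isotopy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:twist}]
By Moser's theorem the orbit map $\DD(X) \to \Omega(X)$ is a fibration with
fibre $\Sy(X)$ over $\o$. Its boundary map
$\pi_1(\Omega(X)) \to \pi_0(\Sy(X))$ takes the loop $(\phi_r^*\o)$ to $[\phi]$,
and it is compatible with the corresponding map for any ball. So the first
statement follows from Theorem \ref{th:ball}.

Let $\phi$ be potentially fragile, and fix a small $s_0>0$. Concatenate three
paths of pairs: $(\id,\o^s)$ as $s$ goes from $0$ to $s_0$, an
$\o^{s_0}$-symplectic isotopy from $\id$ to $\phi^{s_0}$, and $(\phi^s,\o^s)$
as $s$ returns to $0$. The result is a path $(\phi_r,\o^{s(r)})$ from
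$(\id,\o)$ to $(\phi,\o)$ with $\phi_r^*\o^{s(r)} = \o^{s(r)}$. As $\mu$ goes
from $0$ to $1$, the loops $r \mapsto \phi_r^*\o^{\mu s(r)}$ of nondegenerate
forms join $(\phi_r^*\o)$ to the contractible loop $(\o^{s(r)})$.

For $\tau^2$ such a path is provided by \cite[Proposition 1.1]{seidel03}, with
$\o^s = \o + s\beta$, where $\beta$ is the pullback of the area form of $S^2$.
The supports lie in a fixed compact set, which after rescaling is contained in
$\Int T$. Replace $\beta$ by $\chi\beta$, where $\chi = 1$ on that set and
$\chi = 0$ near $\partial T$. The forms $\o + s\chi\beta$ are nondegenerate,
since $\o \wedge \beta = \beta \wedge \beta = 0$, and the previous argument
applies to them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:r4}]
Munteanu \cite{munteanu} found ellipsoids $E \subset \Int E'$ in $\C^2$, both
invariant under the standard torus action, such that the loop
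$L_t = \mathrm{diag}(e^{2\pi it},e^{-2\pi it})$ is not contractible among
symplectic embeddings $E \to E'$. (One can take $E = E(a,b)$ and $E' = E(c,d)$
with $a<c<b<d$ and $c<2a$.) Cut off the Hamiltonian of $L_t$ by a function of
$|z_1|,|z_2|$ which is $1$ near $E$ and $0$ near $\partial E'$, and let $\psi_t$
be the resulting flow. Then $\phi = \psi_1$ belongs to $\Sy(X)$, where
$X = E' \setminus \Int E$. It is not in the identity component. Otherwise
$L_t|E$ would extend to a loop in $\Sy(E')$, which is contractible by
\cite{gromov85}.

Identify $X$ radially with $S^3 \times [0,1]$. The map $\phi$ rotates each
torus orbit, and linear interpolation of the angles deforms it in $\DD(X)$ to a
map $(v,r) \mapsto (L_{\chi(r)}v,r)$. Since $SU(2)$ is simply connected, $\phi$
is joined to the identity by a path $(\phi_r)$ in $\DD(X)$.

The punctured manifold $X$ retracts to the union of $\partial X$ and a radial
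arc. So the only obstruction to the formal triviality of $(\phi_r^*\o)$ lies in
$\pi_2(GL_4^+(\R)/Sp_4(\R))$. This group injects into $\pi_1(Sp_4(\R))$, where
the obstruction becomes the loop formed by $D\phi$ along the arc. The
derivatives $D\psi_t$ show that this loop is homotopic to $(L_t)^{\pm 1}$,
which is contractible. By Corollary \ref{th:twist}, the nontrivial class
$[\phi]$ comes from $\pi_0(\Sy(B))$ for a ball $B \subset X \subset \R^4$.
\end{proof}

It remains to prove Lemma \ref{th:crumple}. We will add to $\Delta$ a normal
oscillation of high frequency, in the manner of Nash and Gromov
\cite{gromov86}. Its pattern comes from an immersion of the punctured torus in
the plane, a device familiar from Kirby's torus trick \cite{kirby69} and from
Guth's symplectic embeddings \cite{guth}. The last step is the two-dimensional
case of Moser's argument for folded forms; compare \cite{cgw}.

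\begin{proof}[Proof of Lemma \ref{th:crumple}]
\emph{Step 1: making the disc totally real.}
Let $J_q$ be the $\o_q$-compatible almost complex structures determined by a
fixed metric, and $J_0$ their value at $t=0$. Choose a closed disc in $\Delta$
containing $C$ in its interior. After a small perturbation which is independent
of $q$, this disc has only finitely many $J_0$-complex tangent planes, all at
interior points. Apply Lemma \ref{th:moser} to these points, and remove small
discs around them. We are left with a compact connected surface
$S \subset \Delta$ which is totally real for $J_0$, and such that $\o_q$ and
$J_q$ are independent of $q$ near $\Delta \setminus \Int S$.

Choose a based family of automorphisms $G_q$ of $TN|S$ with
$G_qJ_0 = J_qG_q$, equal to the identity near $\partial S$ and for $t$ near $0$.
Then $G_{(p,st)}|TS$, $0 \leq s \leq 1$, is a homotopy of monomorphisms from the
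differential of the inclusion to a $J_q$-totally real one. We use Gromov's
parametric $h$-principle for totally real embeddings
\cite[2.4.5]{gromov86}, \cite[\S 19.4]{em}. Given such a family of homotopies,
it provides a $C^0$-small isotopy to a family of totally real embeddings, which
is constant wherever the homotopies are. (It rests on the ampleness of the
relation for each $q$, so $J_q$ may vary with the parameter.) After pulling back
$\o_q$ and $J_q$ by the corresponding move, we may assume that $S$ is totally
real for every $J_q$.

\emph{Step 2: transverse symplectic discs.}
Identify $\Delta$ with $\R^2$, with coordinates $x_1,x_2$. The complex lines in
$\C^2$ which meet an oriented totally real plane transversally and positively
form an open disc in $\C P^1$. We can therefore choose a based family of
$J_q$-complex line fields transverse to $S$, together with unitary
trivializations, all independent of $q$ near $\partial S$. Exponentiate them,
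and apply Darboux's theorem with parameters on the resulting two-dimensional
fibres. For a small disc $D \subset \R^2$ about the origin, with coordinates
$y_1,y_2$, this gives a based family of embeddings $\Phi_q: S \times D \to N$.
They satisfy $\Phi_q(x,0) = x$, meet $\Delta$ only along $S \times 0$, and
\begin{equation} \label{eq:model}
\Phi_q^*\o_q = dy_1 \wedge dy_2 + \theta_q,
\end{equation}
where $\theta_q$ has no $dy_1 \wedge dy_2$ term. Moreover, $\theta_q$ is
independent of $q$ outside $S_1 \times D$, for some compact connected
$S_1 \subset \Int S$.

\emph{Step 3: the pattern.}
Let $I^2$ be the unit square. Remove from $\R^2/\Z^2$ a small disc in the
interior of $I^2$, and immerse the rest in the plane, preserving orientation.
Extend the immersion to a smooth map on the whole torus, perturb it to be
generic in the sense of Whitney \cite{whitney}, and rescale the target. This
gives a $\Z^2$-periodic map $g: \R^2 \to \Int D$ for which the form
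$\rho_0 = g^*(dy_1 \wedge dy_2)$ is positive near $\partial I^2$, and vanishes
transversally on disjoint circles $\gamma_1,\dots,\gamma_k \subset \Int I^2$ and
nowhere else in $I^2$. Each $\gamma_i$ contains a fold point, at which
$g|\gamma_i$ is an immersion. So we can choose $h_i: I^2 \to \R^2$, supported in
$\Int I^2$ near that point and away from the other circles, with
\begin{equation} \label{eq:control}
\int_{\gamma_i} \det(h_i,dg) \neq 0.
\end{equation}
For small $c \in \R^k$ put $g_c = g + \sum_i c_ih_i$ and
$\rho_c = g_c^*(dy_1 \wedge dy_2)$ on $I^2$.

A two-form $\rho$ on $I^2$ which is $C^2$-close to $\rho_0$ again vanishes
transversally on exactly $k$ circles, close to the $\gamma_i$. Let
$a(\rho) \in \R^k$ consist of the integrals of $\rho$ over the discs which they
bound. Since $\rho$ vanishes on the moving boundaries, the derivative of $a$ is
given by integrating the variation of $\rho$ over these discs. At $c = 0$ we
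have $\partial\rho_c/\partial c_i = d\det(h_i,dg)$. By Stokes' theorem and
\eqref{eq:control}, the derivative of $c \mapsto a(\rho_c)$ at $0$ is an
invertible diagonal matrix.

\emph{Step 4: crumpling.}
For a large integer $\ell$, consider those squares $(m + I^2)/\ell$,
$m \in \Z^2$, which meet $S_1$. Their union $R$ lies in $\Int S$, and $\Int R$
is connected and contains $S_1$. For each of these squares, pull back
\eqref{eq:model} by
\[
I^2 \longrightarrow S \times D, \qquad
u \longmapsto \big((m+u)/\ell,\; g_c(u)\big).
\]
The result is $\rho_c + \epsilon_{m,q,c}$, where the second summand comes from
$\theta_q$. Every term of $\theta_q$ contains some $dx_i = du_i/\ell$. Hence
$\epsilon_{m,q,c} = O(1/\ell)$ in the $C^2$-norm with respect to $(u,c)$,
uniformly in $m$ and $q$. By the inverse function theorem there is a $\delta>0$
such that, for all sufficiently large $\ell$, the equation
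\begin{equation} \label{eq:areas}
a(\rho_c + \epsilon_{m,q,c}) = a(\rho_0)
\end{equation}
has exactly one solution $c = c_m(q)$ with $|c| < \delta$. This solution is
smooth in $q$ and based. Fix such an $\ell$.

Define $s_q: S \to D$ to be $g_{c_m(q)}(\ell x - m)$ on the squares which make
up $R$, and $g(\ell x)$ elsewhere. This is smooth because the $h_i$ vanish near
$\partial I^2$. Take $\chi: S \to [0,1]$ equal to $1$ near $R$ and to $0$ near
$\partial S$, and put
\[
e_q(x) = \Phi_q\big(x,\,\chi(x)s_q(x)\big).
\]
Extended by the inclusion outside $S$, this is a based family of embeddings of
$\Delta$. Scaling $s_q$ to zero shows that they are isotopic to the inclusion.
The forms $\sigma_q = e_q^*\o_q$ have the following properties.
\begin{enumerate}
\item[(a)] They are independent of $q$ outside a compact subset of $\Int R$.
\item[(b)] In $R$ they vanish transversally, on disjoint circles which vary
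smoothly with $q$ and bound discs in $\Int R$.
\item[(c)] Their integrals over these discs are independent of $q$, by
\eqref{eq:areas}.
\item[(d)] Their integral over $R$ is independent of $q$. This follows from (a),
Stokes' theorem and the assumption $\int_\Delta \dot\o_q = 0$.
\end{enumerate}

\emph{Step 5: Moser's argument across the folds.}
Reparametrize $e_q$ by a based family of diffeomorphisms supported in $\Int R$,
starting at the identity, so that the union $F$ of the circles in (b) becomes
independent of $q$. Since $\Int R$ is connected, (c) and (d) say that
$\dot\sigma_q$ has integral zero over every component of $\Int R \setminus F$.

In coordinates $(\vartheta,w)$ near $F = \{w = 0\}$ write
$\dot\sigma_q = b_q\, dw \wedge d\vartheta$. Let $\alpha_q'$ be the one-form
$(\int_0^w b_q\,dw)\, d\vartheta$, cut off outside a small neighbourhood of $F$.
It vanishes at the points of $F$. The form $\dot\sigma_q - d\alpha_q'$ has
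compact support in $\Int R \setminus F$ and integral zero over each component.
It therefore has a primitive with compact support in that set, depending
linearly on $\dot\sigma_q$. Adding this to $\alpha_q'$, we obtain a smooth
family $\alpha_q$ with $d\alpha_q = \dot\sigma_q$, which is compactly supported
in $\Int R$ and vanishes at the points of $F$.

Because $\sigma_q$ vanishes only to first order along $F$, the equation
$\sigma_q(Y_q,\cdot) = -\alpha_q$ defines a smooth vector field with compact
support in $\Int R$. Let $\psi_q$ be its flow in the variable $t$. Then
$(e_q\psi_q)^*\o_q = \psi_q^*\sigma_q$ is independent of $q$, and a move which
extends $e_q\psi_q$ has the required property.
\end{proof}

\begin{remark}
Nothing is asserted about convexity of the boundaries of the corks and balls.
For the balls this is unavoidable. A ball with convex contact type boundary has
the standard $\R^4$ as its completion \cite{gromov85,eliashberg92}, so its group
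$\Sy(B)$ is contractible and cannot contain a representative of $[\tau^2]$. In
particular, Corollary \ref{th:two-forms} localizes the uniqueness problem for
symplectic forms but does not solve it.

Proposition \ref{th:skeleton} does not involve the fundamental group. Without
simple connectivity it still gives the `if' part of Theorem \ref{th:ball}, with
a regular neighbourhood of a graph in place of $B$. The restriction to dimension
four is more serious. In dimension $2n$ one would have to crumple cells of
dimension up to $2n-2$, on which degenerate closed two-forms are no longer
determined by finitely many areas. We do not know whether Theorem \ref{th:ball}
holds there.
\end{remark}

\end{document}
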